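# Can we Verify that Two Polyhedra are Homeomorphic?

Claude

*Autonomous unpublished manuscript*

**Abstract**

By a theorem of Markov, no algorithm decides whether two finite simplicial complexes are homeomorphic. This leaves the question whether a positive answer can at least always be verified. Searching for a common subdivision does not suffice, because the Hauptvermutung is false.

We show that the homeomorphism problem for finite simplicial complexes is *recursively enumerable*, and hence equivalent to the halting problem. The complexes need not be manifolds, and their dimension is not bounded.

The proof replaces homeomorphisms by finite approximate descriptions and enumerates those which belong to an actual homeomorphism. It also shows that every homeomorphism between finite complexes is a uniform limit of *computable* homeomorphisms.

## 1 Introduction

Finite simplicial complexes are the standard way of presenting a topological space to a computer. The most basic question about such presentations is whether two of them describe the same space.

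**Definition 1.** The *homeomorphism problem* is the set of all pairs $\langle K,L\rangle$ of finite simplicial complexes whose underlying spaces $|K|$ and $|L|$ are homeomorphic.

The problem is decidable for 2-complexes [OWW00], for closed orientable 3-manifolds [Kup19], and for closed simply connected piecewise linear (PL) manifolds of dimension at least five [NW99]. In general it is undecidable [Mar58]. The recent account of Friedl, Hirsch and Kegel [FHK26] points out that Markov's reduction makes it hard for the class RE of recursively enumerable sets, and leaves RE-completeness undetermined.

An upper bound is harder to obtain. PL homeomorphism is recursively enumerable, since one can search for isomorphic subdivisions. Up to dimension three, homeomorphic complexes have such subdivisions [Bro69]. In higher dimensions this *Hauptvermutung* fails [Mil61], already for 4-manifolds [Don87], and the definition itself only gives the analytic bound $\Sigma^1_1$. We recall the question of semi-decidability from MathOverflow, where we believe it was asked by V. Salo. We know of no published result that places the general problem anywhere in the arithmetical hierarchy.

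We prove that the problem is recursively enumerable. Our starting point is the method by which Alt and Buchin [AB10] showed that the Fréchet distance of surfaces is upper semi-computable. They replace a homeomorphism by a finite record of where the cells of a mesh go, test whether a record comes from a homeomorphism, and enumerate the records which pass. Their test rests on PL approximation in the plane, which fails for general complexes.

We keep the finite records, which we call *sketches*, and replace the test by a *derivation*. We give rules which infer that a sketch comes from a homeomorphism if certain other sketches do. The central rule continues a homeomorphism across a singular stratum by an infinite periodic repetition, after checking a finite condition at a positive distance from the stratum. An induction over the singularities then reduces the problem to manifolds.

Section 2 states the results. Section 3 proves the deformation lemmas that we need. Their geometry is due to Kirby [Kir69], Edwards and Kirby [EK71], and Siebenmann [Sie72a]; we give proofs because we need computable tolerances. Section 4 contains the rules, the proof that they suffice, and the algorithm.

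One point is not constructive. The algorithm contains three fixed rational numbers, independent of the input, which exist by the $\alpha$-approximation theorem in dimensions 4, 5 and 6. We do not determine their values.

## 2 Semi-decidability of the Homeomorphism Problem

It is convenient to work with semialgebraic sets and maps. They are always defined over $\mathbb Q$ and given by formulas. We use three standard facts [BPR06]:

- First-order statements about them are decidable.
- They can be triangulated semialgebraically.
- A solvable first-order condition on finitely many real parameters has a real algebraic solution, which is therefore definable over $\mathbb Q$.

A *space* is a locally compact semialgebraic subset of some $\mathbb R^n$, with the maximum norm $\|\cdot\|$. All sets serving as data are semialgebraic, and all numerical data are rational.

For spaces $X,Y$, let $E(X,Y)$ be the set of all homeomorphisms from an open subset of $X$ onto an open subset of $Y$. These *partial homeomorphisms*, and their domains, are **not** assumed to be semialgebraic. They are composed on their natural domains.

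**Definition 2.** A *sketch* $\sigma$ consists of spaces $X,Y$ and finitely many pairs $(K_l,V_l)$ with $K_l\subset X$ compact and $V_l\subset Y$ open. A map $g\in E(X,Y)$ *realizes* $\sigma$ if $K_l\subset\operatorname{dom}g$ and $g(K_l)\subset V_l$ for all $l$. We write $[\sigma]$ for the set of these maps, and call $\sigma$ *realizable* if $[\sigma]\ne\emptyset$.

Our *main result* is the following.

**Theorem 1.** *The homeomorphism problem for finite simplicial complexes is recursively enumerable. Hence it is RE-complete.*

It follows from a stronger statement, which is better suited to induction.

**Theorem 2.** *The set of realizable sketches is recursively enumerable.*

Call a subset of $E(X,Y)$ *effectively open* if it is the union of the sets $[\sigma]$ over a recursively enumerable family of sketches. Finite intersections of such sets are effectively open.

We will use the following observation twice. Frontiers are taken in $X$.

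$(*)$ Let $g\in E(X,Y)$ be defined on a compact set $N$. If a connected set $B\subset Y$ meets $g(N)$ and misses $g(\operatorname{Fr}N)$, then $B\subset g(N)$.

Indeed, $B\cap g(N)=B\cap g(\operatorname{int}N)$ is closed and open in $B$.

**Lemma 1.** *The following conditions on $g\in E(X,Y)$ define effectively open sets, uniformly in the data.*

*(a) $g$ is defined on $K$ and $(p,g(p))\in R$ for all $p\in K$, where $K$ is compact and $R\subset X\times Y$ is open.*

*(b) $g^{-1}$ lies in a given effectively open subset of $E(Y,X)$.*

*(c) $g\times\mathrm{id}_Z$ lies in a given effectively open subset of $E(X\times Z,Y\times Z)$.*

*Proof.* Condition (a) holds exactly if $K$ is a finite union of compact sets $K_l$ such that $g(K_l)\subset V_l$ for open sets $V_l$ with $K_l\times V_l\subset R$. Such lists can be enumerated.

For (b) and (c) it suffices to treat a single pair $(K,V)$.

We claim that $g^{-1}$ realizes $(K,V)$ exactly if $K$ is covered by finitely many connected open sets $B$, each accompanied by compact sets $\emptyset\neq P\subset N\subset V$ such that $g$ realizes
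$$(N,Y),\qquad (P,B),\qquad(\operatorname{Fr}N,\;Y\setminus\overline B).$$
This is sufficient by $(*)$. For necessity, take for $q\in K$ a small compact neighborhood $N$ of $g^{-1}(q)$, then a small $B\ni q$, then a small $P$, and use compactness of $K$.

Finally, $g\times\mathrm{id}$ realizes $(K,V)$ exactly if $K$ is covered by finitely many compact products $K'\times K''$ for which $g$ realizes a pair $(K',V')$ with $V'\times K''\subset V$. $\square$

*Proof of Theorem 1 from Theorem 2.* For compact $X,Y$, a map $g\in E(X,Y)$ is a homeomorphism $X\to Y$ exactly if $g$ realizes $(X,Y)$ and $g^{-1}$ realizes $(Y,X)$. By Lemma 1 these maps form an effectively open set. By Theorem 2, nonemptiness of an effectively open set is semi-decidable. RE-hardness is Markov's reduction, see [FHK26]. $\square$

Theorem 2 also gives a computable substitute for the Hauptvermutung. Call a homeomorphism $g$ of compact spaces *computable* if some algorithm produces, for every $n$, rational polynomial maps within $2^{-n}$ of $g$ and of $g^{-1}$.

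**Corollary 1.** *Given homeomorphic finite complexes, one can compute a homeomorphism between them. Every homeomorphism between them is a uniform limit of computable ones.*

*Proof.* Choose pairs $(f_n,f_n')$ of rational polynomial maps one after another, subject to the following condition: some homeomorphism $g_n$ satisfies
$$\|g_n-f_i\|<2^{-i}\quad\text{and}\quad\|g_n^{-1}-f_i'\|<2^{-i}$$
for all pairs chosen so far. The condition is semi-decidable by Lemma 1 and Theorem 2. A next pair always exists, by the Weierstrass theorem applied to $g_n$ and $g_n^{-1}$.

The sequences $g_n$ and $g_n^{-1}$ converge uniformly. Their limits are mutually inverse and lie within $2^{-i}$ of $f_i$ and $f_i'$. For the second assertion, start at a large index with a pair approximating the given homeomorphism. $\square$

The semi-computability theorem of [AB10] extends as well.

**Corollary 2.** *Let $K,L$ be homeomorphic finite complexes and let $f:|K|\to\mathbb R^n$, $f':|L|\to\mathbb R^n$ be rational PL maps. Then the Fréchet distance $\inf_g\max_p\|f(p)-f'(g(p))\|$, taken over all homeomorphisms $g:|K|\to|L|$, is upper semi-computable, uniformly in the input.*

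*Proof.* Apply Lemma 1(a) with $R=\{(p,q):\|f(p)-f'(q)\|<a\}$. By Theorem 2 we can then enumerate the rationals $a$ which exceed the distance. $\square$

### 2.1 Charts and depth

A *cone* is a closed semialgebraic set $Z\ni0$ which is invariant under multiplication by positive numbers. Its *link* is $M=\{z\in Z:\|z\|=1\}$. Products of cones are cones. For a finite complex $H$, placed on standard basis vectors, $cH$ denotes the cone which it spans, with $c\emptyset=\{0\}$. By triangulating the link, we can identify any cone with some $cH$.

A *chart* of $X$ is a semialgebraic open embedding $\mathbb R^j\times Z\to X$, where $Z$ is a cone. The set $\mathbb R^j\times0$, and also its image, is the *core*.

**Definition 3.** A space has *depth at most $d$* if each of its points lies on the core of a chart with $\dim Z\le d$. Only the empty space has depth at most $-1$.

In a triangulation, the open star of a simplex $\tau$ is a chart. Its core is the open simplex and its cone is $c(\operatorname{lk}\tau)$. So every space $X$ has depth at most $\dim X$.

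For $X=\mathbb R^j\times Z$, write $X^\circ$ for the complement of the core. Since $X^\circ\cong\mathbb R^{j+1}\times M$,
$$X^\circ\text{ has depth at most }\dim Z-1.\tag{1}$$

## 3 Modifying Homeomorphisms with Computable Tolerances

We call $g\in E(X,X)$ *$\delta$-small on $A$* if it is defined on $A$ and moves each point of $A$ by less than $\delta$. For maps between different spaces we use the following notion.

**Definition 4.** Let $X,Y$ carry continuous *control maps* to $\mathbb R^n$. A point lies *over* $\Omega\subset\mathbb R^n$ if its control value is in $\Omega$. A map $g\in E(X,Y)$ is *$\delta$-controlled over $\Omega$* if $g$ and $g^{-1}$ are defined at all points over $\Omega$ and change their control values by less than $\delta$.

If the control maps are semialgebraic and both preimages of $\Omega$ are compact, this condition is effectively open by Lemma 1.

We write $C^{+r}$ for the closed $r$-neighborhood of $C\subset\mathbb R^n$, and $\Omega^{-r}$ for the set of points at distance more than $r$ from the complement of $\Omega$.

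We will often patch open embeddings which agree on the overlaps of an open cover. The result is an open embedding provided that any two points with the same image lie in a common member of the cover.

### 3.1 Making a map periodic

The first lemma is a form of the wrapping construction of [EK71, Sie72a]. What matters for us is that its constants do not depend on the spaces.

**Lemma 2.** *Let $P,P'$ have control maps to $\mathbb R^c$, and control $\mathbb R^b\times P$ and $\mathbb R^b\times P'$ in $\mathbb R^b\times\mathbb R^c$. Let $\Omega\subset\mathbb R^c$ be open and $\delta\le3^{-b-2}$. Suppose that $g\in E(\mathbb R^b\times P,\mathbb R^b\times P')$ is $\delta$-controlled over $(-11,11)^b\times\Omega$. Then there is a partial homeomorphism $\tilde g$ which*

1. *is $3^b\delta$-controlled over $\mathbb R^b\times\Omega^{-1/2}$,*
2. *commutes with the translations by $10\mathbb Z^b$,*
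3. *agrees with $g$ over $(-3,3)^b\times\Omega^{-1/2}$.*

*If $P=P'$, $A\subset P$, and $g$ fixes all points of $\mathbb R^b\times A$ in its domain, then so does $\tilde g$.*

*Proof.* **Step 1.** We first treat a single coordinate $t$. Assume that $g$ is $\delta$-controlled over $(-10,10)\times\Omega$ with $\delta\le1/10$.

Let $\tau(t)=t+10$. Let $u(t)=t-10$ for $t\le4$ and $u(t)=t$ for $t\ge6$, with $u$ linear in between. Both act on the coordinate $t$ only. Since $u^{-1}$ is 1-Lipschitz, the maps $g$, $u^{-1}gu$ and $\tau g\tau^{-1}$ are all $\delta$-controlled over $(0,10)\times\Omega$. Therefore
$$w=(\tau g\tau^{-1})\circ(u^{-1}gu)^{-1}\circ g$$
is $3\delta$-controlled over $(1,9)\times\Omega^{-3\delta}$.

For $1<t<3$ the two left factors cancel, because $u=\tau^{-1}$ at all points involved. So $w=g$ there. For $7<t<9$ the two right factors cancel, so $w=\tau g\tau^{-1}$ there.

Hence $g$ on $-3<t<3$, the map $w$ on $1<t<9$, and their conjugates by powers of $\tau$ fit together to a map $\tilde g$ on the points over $\mathbb R\times\Omega^{-3\delta}$. Two points with the same image differ in $t$ by less than $6\delta<2$, so they lie in a common piece. Thus $\tilde g$ is an open embedding.

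A point over $[-2,2]\times\Omega^{-6\delta}$ has a preimage in the piece given by $g$. A point over $[2,8]\times\Omega^{-6\delta}$ has one in the piece given by $w$. So $\tilde g$ is $3\delta$-controlled over $\mathbb R\times\Omega^{-6\delta}$.

The formula for $w$ preserves the property concerning fixed points. It also preserves commutation with translations in other coordinates which leave $\Omega$ invariant.

**Step 2.** Apply Step 1 to the $b$ coordinates in turn, counting the others as part of $P$, $P'$ and $\Omega$. The control before each application is at most $3^{b-1}\delta<1/10$. The total loss of margin is $6\delta(1+3+\dots+3^{b-1})<1/2$. $\square$

### 3.2 Extending small embeddings

Apart from the computability of $W$ and $\delta$, the next lemma is due to Siebenmann [Sie72a].

**Lemma 3.** *Let $X$ be a space of depth at most $d$. Let $B\subset U$ and $A\subset V$ be subsets of $X$, with $B$ compact, $A$ closed, and $U,V$ open. One can compute an open set $W$ with $B\subset W\subset U$, and then for each $\varepsilon>0$ a number $\delta>0$, with the following property.*

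*If $g\in E(X,X)$ is $\delta$-small on $U$ and is the identity on $U\cap V$, then there is an $\varepsilon$-small homeomorphism $G$ of $X$ which equals $g$ on $W$ and is the identity on $A\cup(X\setminus U)$.*

*Proof.* We use recursion on $d$, the case $d=-1$ being trivial. The proof is a finite chain of constructions. All sets in it are chosen independently of $g$ and $\varepsilon$, by searching for semialgebraic data with decidable properties. The tolerances are then computed from the last construction back to the first.

**Claim 1.** *Let $X=\mathbb R^a\times\mathbb R^b\times Z$ with $\dim Z\le d$. Write $p=(x,y,z)$ and $N=\{\|p\|\le13\}$. From $\varepsilon$ one can compute $\delta$ such that the following holds. If $g$ is $\delta$-small on $N$ and is the identity on $N\cap\{\|x\|\ge1\}$, then some $\varepsilon$-small homeomorphism $G$ of $X$ equals $g$ on $\{\|p\|\le2\}$ and is the identity outside $O=\{\|x\|\le2,\ \|p\|\le6\}$.*

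*Proof of Claim 1.* Let $\delta\le3^{-b-2}$. By $(*)$, the set $g(\operatorname{int}N)$ contains $\{\|p\|<12\}$. So Lemma 2 applies to $g|\operatorname{int}N$, with $P=\mathbb R^a\times Z$ controlled by inclusion and $\Omega=\{\|(x,z)\|<12\}$.

The resulting periodic map descends to an open embedding $\bar g$ of $\{\|(x,z)\|<11\}$ into $\mathbb R^a\times\mathbb T^b\times Z$. Here $\mathbb T=\mathbb R/10\mathbb Z$ is realized as the boundary of a square of perimeter 10. The map $\bar g$ is $3^b\delta$-small and is the identity where $\|x\|\ge1$.

By (1), the space $\mathbb R^a\times\mathbb T^b\times(Z\setminus0)$ has depth at most $d-1$. Apply the lemma to it with
$$B'=\{\|x\|\le3,\ 4\le\|z\|\le6\},\qquad U'=\{\|x\|<4,\ 3<\|z\|<7\},$$
$$A'=\{\|x\|\ge2\},\qquad V'=\{\|x\|>1\},$$
and with tolerance $\eta=\min(\varepsilon,1)/10$. For a computable $\delta\le3^{-b}\eta$ we get an $\eta$-small homeomorphism $G'$ which equals $\bar g$ on $B'$ and is the identity on $A'$ and outside $U'$. Put
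$$g'=\begin{cases}\bar g&\text{on }\{\|x\|<3,\ \|z\|<6\},\\ G'&\text{on }\{\|z\|>4\},\\ \mathrm{id}&\text{on }\{\|x\|>2\}.\end{cases}$$
The definitions agree on overlaps, and any two points at distance less than 1 lie in a common piece. So $g'$ is an $\eta$-small open embedding of the connected space $\mathbb R^a\times\mathbb T^b\times Z$ into itself. It is the identity outside a compact set, so its image is closed, and it is a homeomorphism.

Lift $g'$ to a $2\eta$-small homeomorphism $\hat g$ of $X$. It equals $g$ on $\{\|p\|<3\}$ and is the identity where $\|x\|>2$.

Finally, let $\gamma(p)=p$ for $\|p\|\le3$, and $\gamma(p)=(6-9/\|p\|)\,p/\|p\|$ otherwise. This is a 3-Lipschitz homeomorphism of $X$ onto $\{\|p\|<6\}$ which does not increase $\|x\|$. Moreover, $\|\gamma(p)-\gamma(q)\|\to0$ as $\|p\|\to\infty$ with $\|p-q\|\le1$. Hence $\gamma\hat g\gamma^{-1}$ and its inverse extend continuously by the identity. The extension is the required $G$, and Claim 1 is proved.

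Call a compact set $B$ *good* if the assertion of the lemma holds for it, for all $U,A,V$. Goodness can be transported along semialgebraic open embeddings. Indeed, we may shrink $U$ to have compact closure in the image, and moduli of continuity of semialgebraic maps on compact sets are computable.

**Claim 2.** *If $B_1\subset B$ is good, and $B\setminus W'$ is good for every open $W'\supset B_1$, then $B$ is good.*

*Proof of Claim 2.* Choose an open $V'\supset A$ with $\overline{V'}\subset V$. The data $(B_1,U,\overline{V'},V)$ give $W_1$ and $G_1$. Then $G_1^{-1}g$ is the identity on $U\cap(V'\cup W_1)$.

Choose an open $W'\supset B_1$ with $\overline{W'}\subset W_1$. Applied to $G_1^{-1}g$, the data $(B\setminus W',\,U,\,A\cup\overline{W'},\,V'\cup W_1)$ give $W_2$ and $G_2$. Take $W=W'\cup W_2$ and $G=G_1G_2$. This proves Claim 2.

Write $B$ as a finite union of compact sets, each contained in a chart with $\dim Z\le d$. By Claim 2 it suffices to treat $X=\mathbb R^j\times Z$. Compact subsets of $X^\circ$ are good by (1) and recursion. By Claim 2 again, we may assume that $B$ lies in the core.

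Choose a cubical grid in the core so fine that all cubes meeting $B$ lie in $U$, and those which also meet $A$ lie in $V$. Consider all faces of the cubes meeting $B$. Let $D_0$ be the union of the faces which meet $A$. List the others as $F_1,\dots,F_m$ by nondecreasing dimension, and put $D_i=D_{i-1}\cup F_i$.

We construct open sets $W_i$ with $D_i\subset W_i\subset U$, and small homeomorphisms $G_i$ fixing $A\cup(X\setminus U)$, such that $g_i=G_i^{-1}g_{i-1}$ is the identity on $W_i$. Start with $g_0=g$ and $W_0=U\cap V$.

If $F_i\subset D_{i-1}$, nothing has to be done. Otherwise $F_i\cap D_{i-1}=\partial F_i$. Split $\mathbb R^j=\mathbb R^a\times\mathbb R^b$ with $\mathbb R^a$ parallel to $F_i$. After PL changes of the individual coordinates we have
$$F_i=\{\|x\|\le14\}\times0\times0,\qquad F_i\setminus W_{i-1}\subset\{\|x\|<1\}.$$
After rescaling $(y,z)$ we also have
$$N\subset U\setminus(A\cup D_{i-1}),\qquad N\cap\{\|x\|\ge1\}\subset W_{i-1}.$$
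Now Claim 1, applied to $g_{i-1}$, gives $G_i$, and we can take
$$W_i=(W_{i-1}\setminus O)\cup\{\|x\|<13,\ \|(y,z)\|<2\}.$$
The lemma follows with $W=W_m$ and $G=G_1\cdots G_m$. $\square$

### 3.3 Gluing local maps

As in the work of Cheeger and Kister [CK70], extension allows us to glue maps which agree only approximately.

**Lemma 4.** *Let $X\subset\mathbb R^n$ be a space, controlled by inclusion. Let $C_1,\dots,C_m\subset\mathbb R^n$ be compact, and let $r,\varepsilon>0$ be such that all $X\cap C_i^{+r}$ are compact.*

*(a) One can compute $\delta>0$ such that the following holds for every space $O$ with any control map to $\mathbb R^n$. If for each $i$ some $g_i\in E(X,O)$ is $\delta$-controlled over $C_i^{+r}$, then some $g\in E(X,O)$ is $\varepsilon$-controlled over $\bigcup C_i$.*

*(b) If $X=\mathbb R^k$, $r=\varepsilon=1$, and the $C_i$ are cubes of the unit grid, one can take for $\delta$ a rational $\delta_k\le1$ which depends only on $k$.*

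*Proof.* We first show that for $m=2$ we can obtain control even over $(C_1\cup C_2)^{+s}$, where $s=r/5$.

Let $B=X\cap C_1^{+3s}\cap C_2^{+3s}$. Let $U$ consist of the points of $X$ at distance less than $4s$ from both $C_1$ and $C_2$. Put $\eta=\min(\varepsilon,s)/4$. For $\delta\le\eta$ the map $g_2^{-1}g_1$ is $2\delta$-small on $U$. So for a computable $\delta\le\eta$, Lemma 3 with $A=V=\emptyset$ gives an $\eta$-small homeomorphism $G$ with $g_2G=g_1$ on $B$.

Use $g_1$ at distance less than $3s$ from $C_1$, and $g_2G$ at distance less than $3s$ from $C_2$. Let $g$ be the restriction of this map to the points at distance less than $2s$ from $C_1\cup C_2$. It changes control values by less than $2\eta$. Points with the same image are therefore at distance less than $s$ and lie in a common piece, so $g$ is an open embedding. A point $q$ over $C_1^{+s}$ has the preimage $g_1^{-1}(q)$, and one over $C_2^{+s}$ has the preimage $G^{-1}g_2^{-1}(q)$. This settles $m=2$, and (a) follows by iteration.

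For (b), color the cubes by their positions modulo 3, and add one of the $3^k$ color classes at a time. Cubes of one color are at distance at least 2. Hence, in each step, $(B,U)$ splits into disjoint parts, one for each new cube. Up to translation, these parts come from a finite list which depends only on $k$. Apply Lemma 3 to each part separately and compose the resulting homeomorphisms, which move disjoint sets. The tolerance is then independent of the family of cubes. $\square$

## 4 Enumerating the Realizable Sketches

A *rule* consists of finitely many sketches, its *premises*, and a further sketch, its *conclusion*. It is *sound* if the conclusion is realizable whenever all premises are. We also allow an effectively open set as a premise. This stands for all rules obtained by substituting a sketch from its enumeration.

We will give eight recursively enumerable families R1–R8 of sound rules. A sketch is *derivable* if it results from finitely many applications of them. Derivable sketches are thus realizable and can be enumerated.

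**Definition 5.** A partial homeomorphism is *certifiable* if every sketch which it realizes is derivable.

We must show that every partial homeomorphism is certifiable. Restrictions of certifiable maps are certifiable. Also, an effectively open premise can be derived as soon as it contains a certifiable map. Throughout, the conclusion of a rule is called $\sigma$ and its pairs are called $(K_l,V_l)$.

### 4.1 Composition and locality

**R1.** Conclude $\sigma$, without premises, if a semialgebraic partial homeomorphism realizes it.

**R2.** Conclude $\sigma$ from the sketches $(K_l,W_l)_l$ and $(\overline{W_l},V_l)_l$, where the $W_l$ are open sets with compact closure in a third space.

**R3.** Conclude $\sigma$ from $\{g:g^{-1}\in[\sigma]\}$.

**R4.** Conclude a sketch $\sigma$ from $X\times Z$ to $Y\times Z$ from $\{g:g\times\mathrm{id}_Z\in[\sigma]\}$.

These rules are evidently sound. They show that semialgebraic partial homeomorphisms are certifiable, and that certifiability is preserved by composition, inversion, and products with an identity. For composition, if $g_2g_1$ realizes $\sigma$, choose $g_1(K_l)\subset W_l\subset\overline{W_l}\subset g_2^{-1}(V_l)$. In particular, we may pass freely to charts and to open semialgebraic subspaces.

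**R5.** Let $\sigma$ be a sketch from $X\subset\mathbb R^n$ to $Y$. Take $C_i,r,\varepsilon,\delta$ as in Lemma 4(a), with $\bigcup K_l\subset\bigcup C_i$. Take an open $O\subset Y$ with a semialgebraic control map $f$ such that all $f^{-1}(C_i^{+r})$ are compact and $f^{-1}(K_l^{+\varepsilon})\subset V_l$ for all $l$. Conclude $\sigma$ from the premises
$$\{g\in E(X,O): g\text{ is }\delta\text{-controlled over }C_i^{+r}\},\qquad i=1,\dots,m.$$

This is sound by Lemma 4(a).

**Lemma 5.** *If $h\in E(X,Y)$ is certifiable near each point of its domain, then it is certifiable.*

*Proof.* Let $h$ realize $\sigma$. Choose $\varepsilon$ such that $h$ is defined on $X\cap K_l^{+2\varepsilon}$ and maps it into $V_l$. Cover $\bigcup K_l$ by small cubes $C_i$, and choose $r$, so that each $X\cap C_i^{+2r}$ is compact and lies in an open set on which $h$ is certifiable. These data determine $\delta$.

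Let $O$ be an open semialgebraic neighborhood of $h(X\cap\bigcup C_i^{+2r})$ with compact closure in the range of $h$. Let $f$ be a rational polynomial map which differs from $h^{-1}$ on $O$ by less than $\min(\delta,r,\varepsilon)$.

Then $f^{-1}(C_i^{+r})$ is a closed subset of the compact set $h(X\cap C_i^{+2r})$, and $f^{-1}(K_l^{+\varepsilon})\subset V_l$. Each premise of R5 contains a certifiable restriction of $h$. $\square$

### 4.2 Crossing the core

Let $X=\mathbb R^j\times Z$ and $Y=\mathbb R^j\times Z'$, where the cones have links $M$ and $M'$. Let $t:(0,\infty)\to\mathbb R$ be a decreasing semialgebraic homeomorphism. The coordinates $(x,\,t(\|z\|),\,z/\|z\|)$ identify $X^\circ$ and $Y^\circ$ with $\mathbb R^{j+1}\times M$ and $\mathbb R^{j+1}\times M'$. We control both by $(x,t)$, and regard the cores as lying at $t=+\infty$. Put $D=\{\|x\|\le1,\ \|z\|\le1\}\subset X$.

**R6.** Let $\sigma$ be a sketch from $X$ to $Y$ with all $K_l\subset\operatorname{int}D$. Take $t$ as above and $\delta\le3^{-j-3}$. Put $\eta=3^{j+1}\delta$ and $\rho=t^{-1}(-1)$. Require that for all $l$ and all $(x',z')\in Y$,
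$$(x,z)\in K_l,\quad\|z\|\le\rho,\quad\|z'\|\le\rho,\quad\|x'-x\|\le2\eta\quad\Longrightarrow\quad(x',z')\in V_l.\tag{2}$$
Conclude $\sigma$ from the set of all $g\in E(X^\circ,Y^\circ)$ such that

- $g$ is $\delta$-controlled over $[-11,11]^{j+1}$,
- $g$ realizes the pair $(D\cap\{t\le0\},\ \{t<1\})$,
- $g$ realizes the pairs $(K_l\cap\{t\le0\},\ V_l\cap Y^\circ)$.

**Lemma 6.** *R6 is sound.*

*Proof.* Let $g$ satisfy the premise. Lemma 2, with $b=j+1$ and $c=0$, gives a homeomorphism $\tilde g:X^\circ\to Y^\circ$ which changes $(x,t)$ by less than $\eta\le1/9$ and equals $g$ over $(-3,3)^{j+1}$.

The displacement in $x$ need not tend to zero at the core. To achieve this, put
$$\lambda(t)=\max(1,t-2),\qquad\gamma(x,t,m)=(x/\lambda(t),\,t,\,m),\qquad G=\gamma\tilde g\gamma^{-1}.$$
Suppose that $G$ takes a point over $(x,t)$ to one over $(x',t')$. Then $|t'-t|<\eta$ and $\|\lambda(t')x'-\lambda(t)x\|<\eta$. As $\lambda$ is 1-Lipschitz,
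$$\|x'-x\|\le\frac{(\|x\|+1)\,\eta}{\lambda(t')}.\tag{3}$$
The same holds for $G^{-1}$. Hence $G$ extends, by the identity on the core, to a homeomorphism $X\to Y$. It equals $g$ where $\|x\|<1$ and $|t|<2$.

On $\operatorname{int}D$, use $g$ where $t<2$ and $G$ where $t>-2$. The first two conditions of the premise ensure that $g$ is defined where it is needed. Points with $t\le-2$ are mapped into $\{t<1\}$, and points with $t\ge2$ into $\{t>1\}$. So the combined map is an open embedding.

It maps $K_l\cap\{t\le0\}$ into $V_l$ by the premise. It maps the rest of $K_l$ into $V_l$ by (3) and (2). $\square$

We say that $h\in E(X,Y)$ *fixes the core* if $h(x,0)=(x,0)$ whenever $(x,0)\in\operatorname{dom}h$.

**Lemma 7.** *Suppose that all elements of $E(X^\circ,Y^\circ)$ are certifiable. Then every $h\in E(X,Y)$ which fixes the core is certifiable near each core point of its domain.*

*Proof.* After restricting $h$ to a neighborhood of the given point, injectivity shows that $h(p)$ is on the core exactly if $p$ is. Translate and dilate $\mathbb R^j$ on both sides, and then dilate the cones. In this way we arrange that the given point lies in $\operatorname{int}D$, and that $h$ and $h^{-1}$ are defined on the tubes $\Theta\subset X$ and $\Theta'\subset Y$ given by $\|x\|\le11$, $\|z\|\le1$.

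Let $h|\operatorname{int}D$ realize $\sigma$. Since $h$ fixes the core, $(x,0)\in K_l$ implies $(x,0)\in V_l$. By compactness there are $\delta\le 3^{-j-3}$ and $\rho_0\le1$ such that (2) holds for all $\rho\le\rho_0$. It remains to choose the coordinate $t$ so that $h$ hardly changes it.

For $p$ in the compact set $\Theta\cup h^{-1}(\Theta')$, let $a(p)$ and $a'(p)$ be the norms of the cone coordinates of $p$ and $h(p)$. These continuous functions have the same zeros, and at these zeros $h$ preserves $x$. Fix an integer $\nu>48/\delta$. By compactness we can successively choose rationals $\rho_0\ge r_0>r_1>\dots>r_\nu>0$ such that
$$\min(a,a')\le r_0\ \Longrightarrow\ h\text{ changes }x\text{ by less than }\delta,$$
$$\min(a,a')\le r_{i+1}\ \Longrightarrow\ \max(a,a')<r_i.$$

Choose $t$ with $t(r_i)=-12+24i/\nu$. The closed interval between $t(a(p))$ and $t(a'(p))$ never contains two consecutive values $t(r_i)$. So it does not contain $[0,1]$, and if one of its ends lies in $[-11,11]$, its length is at most $48/\nu<\delta$.

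Thus the restriction of $h$ to $X^\circ$ satisfies the premise of R6. It is certifiable by hypothesis, so $\sigma$ is derivable. $\square$

### 4.3 Manifolds

We next treat spaces which are topological manifolds without boundary. Their triangulations need not be PL manifolds.

A finite complex is a *homology $m$-manifold* if the link of each nonempty simplex $\tau$ has the integral homology of $S^{m-\dim\tau-1}$. It is a *homology $m$-sphere* if in addition it has the homology of $S^m$. A map $F:\Sigma\to S^k$ is an *$\alpha$-equivalence* if there are a map $F'$ and homotopies $FF'\simeq\mathrm{id}$ and $F'F\simeq\mathrm{id}$ such that the tracks of the first, and the $F$-images of the tracks of the second, have diameter less than $\alpha$.

We use the following published theorems.

**(T1)** For $k\le3$ and $k\ge7$, every homeomorphism of $\mathbb R^k$ can be approximated uniformly on compact sets by PL homeomorphisms. See [Moi77] for $k\le3$, and [Con63] together with [Kir69] for $k\ge7$.

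**(T2)** An open embedding into $S^k=\mathbb R^k\cup\{\infty\}$ of a neighborhood of a cube $Q\subset\mathbb R^k$ agrees on $Q$ with a homeomorphism of $S^k$. If the image lies in $\mathbb R^k$, this homeomorphism can be chosen to fix $\infty$. This is the generalized Schoenflies theorem [Bro60].

**(T3)** For $k\ge4$, a finite complex is a closed topological $k$-manifold if and only if it is a homology $k$-manifold with simply connected vertex links. See [Can79, Edw80]; for $k=4$ this follows from Perelman's theorem [MT07].

**(T4)** For $k\ge4$, a closed simply connected $k$-manifold with the homology of $S^k$ is homeomorphic to $S^k$ [New66, Fre82].

**(T5)** For $k\ge4$ and $\theta>0$ there is $\alpha>0$ such that every $\alpha$-equivalence from a closed $k$-manifold to $S^k$ is within $\theta$ of a homeomorphism. This is the $\alpha$-approximation theorem of [CF79] for $k\ge5$ and of [FW91] for $k=4$; see also [LN22, Section 4].

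**(T6)** For $k\ge5$, a proper surjection between $k$-manifolds without boundary, whose fibers are contractible compact polyhedra, is a uniform limit of homeomorphisms [Sie72b].

Homology is computable, and triviality of a finitely presented group is semi-decidable. So the condition in (T3) is semi-decidable, as is contractibility of a finite complex. Applying (T3) to suspensions shows that for a homology $m$-sphere $H$ with $m\ge3$, the space $\mathbb R\times cH$ is a manifold, and so is $cH$ if $H$ is simply connected.

**Dimensions four to six.** Let $k\in\{4,5,6\}$ and $Q_0=[0,1]^k$. Identify $\mathbb R^k\cup\{\infty\}$ with the round sphere by stereographic projection. Choose $\theta$ such that two points of $S^k$ within $\theta$ of each other, one of them in $Q_0^{+2}$, both lie in $\mathbb R^k$ and differ there by less than $\delta_k/2$. Fix a rational $\alpha_k$ for this $\theta$ by (T5). These are the three constants mentioned in the introduction. By rescaling, they will serve for every precision.

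**R7.** Let $\Sigma$ be a finite complex which is a closed $k$-manifold, and let $\sigma$ be a sketch from $\mathbb R^k$ to $\Sigma$. Take finitely many cubes $Q$ of a grid of width $s$ which cover $\bigcup K_l$. Let $a_Q$ be the translation and dilation taking $Q$ to $Q_0$. Take an open $O\subset\Sigma$ and a semialgebraic control map $f:O\to\mathbb R^k$ with $f^{-1}(K_l^{+s})\subset V_l$.

For each $Q$, take a semialgebraic $\alpha_k$-equivalence $F_Q:\Sigma\to S^k$, with semialgebraic homotopy inverse and homotopies. Require that
$$\|F_Q(q)-a_Qf(q)\|<\delta_k/2\tag{4}$$
whenever one of these two points is defined and lies in $Q_0^{+2}$. In particular, both must then be defined and finite. Conclude $\sigma$ without premises.

To see that R7 is sound, let $e_Q$ be a homeomorphism within $\theta$ of $F_Q$. If one of $e_Q(q)$ and $a_Qf(q)$ lies in $Q_0^{+1}$, then by (4) both are defined and they differ by less than $\delta_k$. So $e_Q^{-1}a_Q$, restricted to the preimage of $O$, is $s\delta_k$-controlled over $Q^{+s}$. Lemma 4(b), rescaled by $s$, gives a map which is $s$-controlled over the union of the cubes. This map realizes $\sigma$.

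**Lemma 8.** *If $k\in\{4,5,6\}$ and the finite complex $\Sigma$ is homeomorphic to $S^k$, then every $h\in E(\mathbb R^k,\Sigma)$ is certifiable.*

*Proof.* Let $h$ realize $\sigma$, and put $K_*=\bigcup K_l$. Choose $s$ with $K_*^{+5s}\subset\operatorname{dom}h$ and $h(K_l^{+2s})\subset V_l$. Use the grid cubes which meet $K_*$. Let $O\supset h(K_*^{+4s})$ have compact closure in the range of $h$, and let $f$ be a rational polynomial map close to $h^{-1}$ on $O$. Then $f^{-1}(K_l^{+s})\subset V_l$.

By (T2) there are homeomorphisms $e_Q:\Sigma\to S^k$ which equal $a_Qh^{-1}$ on $h(Q^{+3s})$. By simplicial approximation, choose semialgebraic maps $F_Q$ and $F_Q'$ close to $e_Q$ and $e_Q^{-1}$. Both composites are close to the identity. Straight-line homotopies, followed by semialgebraic neighborhood retractions, show that $F_Q$ is an $\alpha_k$-equivalence if the approximations are close enough.

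For close approximations, either alternative in the requirement (4) forces $q\in h(Q^{+3s})$. There both points in (4) are close to $a_Qh^{-1}(q)$. So R7 derives $\sigma$. $\square$

**Higher dimensions.** Using R7 in every dimension would require infinitely many unknown constants. Instead we reduce the dimension, by the familiar device of replacing a cone point with a contractible manifold.

Let $k\ge7$, and let $P$ be a homology $(k-1)$-manifold. Let $v$ be a vertex with link $H$ such that the subcomplex $W$ of simplices not containing $v$ is contractible. Such pairs $(P,v)$ can be enumerated. Put $N=|P|\setminus\{v\}$ and define $q:N\to cH$ by
$$q(W)=0,\qquad q\big((1-\mu)p+\mu v\big)=\frac{\mu}{1-\mu}\,p\quad(p\in|H|,\ 0\le\mu<1).$$
By (T3), $\mathbb R\times N$ and $\mathbb R\times cH$ are $k$-manifolds. By (T6), the semialgebraic map $F=\mathrm{id}_{\mathbb R}\times q$ between them is a uniform limit of homeomorphisms.

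**R8.** Conclude a sketch $\sigma$ from $\mathbb R^k$ to $\mathbb R\times cH$ from the sketch $(K_l,F^{-1}(V_l))_l$.

If $g$ realizes the premise, then $F'g$ realizes $\sigma$ for every homeomorphism $F'$ close enough to $F$. So R8 is sound. Conversely, if $h$ realizes $\sigma$, then $F'^{-1}h$ realizes the premise for $F'$ close enough to $F$. Consequently:

$(**)$ If all elements of $E(\mathbb R^k,\mathbb R\times N)$ are certifiable, then so are all elements of $E(\mathbb R^k,\mathbb R\times cH)$.

The next lemma supplies the pairs $(P,v)$. Its proof is Kervaire's surgery argument [Ker69], carried out away from the singularities.

**Lemma 9.** *For every homology $m$-sphere $H$ with $m\ge5$ there is a pair $(P,v)$ as above such that the link of $v$ is a subdivision of $H$ and $N$ is a topological $(m+1)$-manifold.*

*Proof.* Let $H_0$ be the complement of the $(m-4)$-skeleton in $|H|$. Homology spheres of dimension at most two are PL spheres, so $H_0$ is an open PL manifold. It deformation retracts to the dual 3-skeleton. By Alexander duality it is connected, and its first and second homology groups vanish. Hence it is smoothable and stably parallelizable. The removed skeleton is nowhere dense and does not locally separate $|H|$, so $\pi_1(H_0)\to\pi_1(H)$ is onto.

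Perform framed surgeries in $H_0$ on finitely many circles generating $\pi_1(H_0)$. The result is simply connected and stably parallelizable. Since $m\ge5$, its second homology equals that of the trace, which is free on the attached 2-handles. By the Hurewicz theorem and general position, this basis is represented by disjoint embedded 2-spheres. Their normal bundles are stably trivial of rank at least three, hence trivial. Perform surgeries on them as well. The result is still simply connected.

All this happens in a compact part of $H_0$. After triangulating, we may therefore attach the same handles to $|H|\times[0,1]$. We obtain a polyhedron $T$ with ends $H$ and $H'$. It is simply connected, since the 2-handles kill $\pi_1(H)$. So is $H'$, by the surjectivity argument above. The 3-handles cancel the 2-handles homologically, so $H_*(T,H)=0$, and dually $H_*(T,H')=0$.

Thus $H'$ is a simply connected homology sphere, and the union $W$ of $T$ with a compact cone on $H'$ is contractible. Let $P$ be obtained from $W$ by attaching a cone on $H$ with apex $v$. Every point of $N$ has a neighborhood which is open in a PL manifold, in $\mathbb R\times|H|$, or in $cH'$. All three are manifolds by (T3). $\square$

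**Lemma 10.** *Every partial homeomorphism between spaces which are topological $k$-manifolds is certifiable.*

*Proof.* We use induction on $k$.

**Step 1.** *All elements of $E(\mathbb R^k,\mathbb R^k)$ are certifiable.* For $k=4,5,6$ this follows from Lemma 8. Otherwise, by Lemma 5 and (T2), it suffices to treat homeomorphisms of $\mathbb R^k$. By (T1), a sketch realized by one of them is realized by a PL embedding of a large cube. The existence of such an embedding with a given number of simplices is a first-order condition on its coordinates. So there is one defined over $\mathbb Q$, and R1 applies.

By Step 1, composition and Lemma 5, it now suffices to show that each point of a $k$-manifold $Y$ lies in the range of *some* certifiable element of $E(\mathbb R^k,Y)$. We may assume that $Y=\mathbb R^j\times Z$ and that the point is on the core. Then $Y$ is itself a cone $c\Lambda$, and local homology shows that $\Lambda$ is a homology $(k-1)$-sphere.

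**Step 2.** *The case $k\le6$.* For $k\le3$, $\Lambda$ is a PL sphere, so $Y$ is semialgebraically homeomorphic to $\mathbb R^k$. For $k=4,5,6$, $Y$ embeds semialgebraically as an open subset of the suspension of $\Lambda$. This suspension is a closed manifold, and a sphere by (T4). So Lemma 8 applies.

**Step 3.** *The case $k\ge7$, $j\ge1$.* Write $Y=\mathbb R\times cH$. By local homology, $H$ is a homology $(k-2)$-sphere. Take $N$ from Lemma 9. By induction, all elements of $E(\mathbb R^{k-1},N)$ are certifiable. By R4, Step 1 and Lemma 5, so are all elements of $E(\mathbb R^k,\mathbb R\times N)$. Now apply $(**)$.

**Step 4.** *The case $k\ge7$, $j=0$.* Here $Y=Z$. Every point of $Z\setminus0$ lies on the core of a chart with $j\ge1$. By Steps 1 and 3, all elements of $E(\mathbb R^k\setminus0,Z\setminus0)$ are certifiable. Since $Z$ is a manifold, some $h\in E(\mathbb R^k,Z)$ satisfies $h(0)=0$. Regarding $\mathbb R^k$ as a cone with core $\{0\}$, Lemma 7 shows that $h$ is certifiable near $0$. $\square$

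### 4.4 Semi-deciding the homeomorphism problem

A general homeomorphism need not respect the cores of our charts, and may send them to wildly embedded sets. We handle this by factoring it locally into maps covered by Lemmas 7 and 10. The set $S$ below is the usual intrinsic stratum, compare [Kin85].

**Lemma 11.** *Every partial homeomorphism between spaces is certifiable.*

*Proof.* We use induction on a common bound $d$ for the depths, the case $d=-1$ being trivial. By (1), the induction hypothesis and Lemma 7 give:

$(\dagger)$ If $\dim Z,\dim Z'\le d$, then an element of $E(\mathbb R^j\times Z,\mathbb R^j\times Z')$ which fixes the core is certifiable near each core point of its domain.

**Claim 3.** *Let $X=\mathbb R^j\times Z$ with $\dim Z\le d$, and let $p$ lie on the core. Let $S$ be the set of all images of $p$ under elements of $E(X,X)$. Then there are an integer $k$, a cone $Z_1$ with $\dim Z_1\le d$, and a certifiable $\varphi\in E(X,\mathbb R^k\times Z_1)$ defined at $p$, such that the preimage of the core is $S\cap\operatorname{dom}\varphi$.*

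*Proof of Claim 3.* Triangulate the link of $Z$. This divides $X$ into finitely many pieces: the core, and the products of $\mathbb R^j$ with the positive multiples of an open simplex. Each piece is the core of a chart whose cone has dimension at most $d$ and whose other points lie in pieces of higher dimension. Translations in these charts show that $S$ is a union of pieces. In particular, $S$ is semialgebraic.

Take a piece in $S$ of maximal dimension $k$, with its chart $\mathbb R^k\times Z_1$. This chart meets $S$ exactly in its core. Some partial homeomorphism of $X$ takes $p$ into this piece, and $S$ is invariant under partial homeomorphisms. This gives a map $\varphi$ with all the stated properties, except possibly certifiability.

It follows that $S$ is closed near $p$ and is a $k$-manifold near $p$. By its definition, it is then a $k$-manifold everywhere. Since $S$ is invariant under translating $\mathbb R^j$ and dilating $Z$, we have $S=\mathbb R^j\times Z_0$, where $Z_0$ is closed and thus a cone.

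Let $\varphi_0\in E(S,\mathbb R^k)$ be the restriction of $\varphi$. It is certifiable by Lemma 10. The map
$$\chi=(\varphi_0\times\mathrm{id}_{Z_1})^{-1}\circ\varphi$$
goes from $\mathbb R^j\times Z$ to $S\times Z_1=\mathbb R^j\times(Z_0\times Z_1)$. It sends $s\in S$ to $(s,0)$, so it fixes the core $\mathbb R^j$. Furthermore,
$$\dim(Z_0\times Z_1)=(k-j)+\dim Z_1\le\dim X-j\le d.$$
By $(\dagger)$, $\chi$ is certifiable near $p$. Hence so is $\varphi=(\varphi_0\times\mathrm{id})\chi$. Restricting $\varphi$ proves Claim 3.

Now let $h\in E(X,Y)$ and $p\in\operatorname{dom}h$. Pass to charts with $p$ and $h(p)$ on their cores. Claim 3 gives certifiable maps $\varphi$ at $p$ and $\psi$ at $h(p)$, with targets $\mathbb R^k\times Z_1$ and $\mathbb R^{k'}\times Z_1'$.

The two sets $S$ consist of the points of one and the same local homeomorphism type, so $h$ matches them. Therefore $g=\psi h\varphi^{-1}$ restricts to a partial homeomorphism $g_0$ between the cores, and $k=k'$ by invariance of domain.

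The map $g_0$ is certifiable by Lemma 10. The map $\beta=(g_0\times\mathrm{id})^{-1}g$ fixes the core, so it is certifiable near $\varphi(p)$ by $(\dagger)$. Thus
$$h=\psi^{-1}\circ(g_0\times\mathrm{id})\circ\beta\circ\varphi$$
is certifiable near $p$. Lemma 5 completes the induction. $\square$

The algorithm does not have to find the set $S$ or this factorization. They only serve to show that a finite derivation exists, which exhaustive search then finds.

---
**Algorithm 1**: VerifyHomeomorphic($K,L$)

**Input**: Finite simplicial complexes $K,L$

**Output**: *true* if $|K|$ and $|L|$ are homeomorphic; otherwise the algorithm does not halt

1. Let $\sigma_1,\sigma_2,\dots$ be the enumeration, given by Lemma 1, for the set of homeomorphisms $|K|\to|L|$.
2. Set $\mathcal D=\emptyset$.
3. For $n=1,2,\dots$:
   - For each of the first $n$ rules in an enumeration of R1–R8, add its conclusion to $\mathcal D$ if all its premises are in $\mathcal D$.
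   - If one of $\sigma_1,\dots,\sigma_n$ is in $\mathcal D$, output *true* and halt.

---

Each rule is specified by finite data subject to semi-decidable conditions, so the enumeration in line 3 exists. Equality of sketches is a first-order condition and hence decidable. By soundness, only realizable sketches enter $\mathcal D$. By Lemma 11, every realizable sketch has a finite derivation, and so enters $\mathcal D$ if the loop runs long enough. Without the halting test, the loop therefore enumerates exactly the realizable sketches. This establishes Theorem 2, and with it Theorem 1.
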